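\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip}

\title[Deviation probabilities for arbitrary discrete structures]{Deviation probabilities for arithmetic progressions and arbitrary discrete structures}
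\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a formula for the asymptotic upper tail rate of the number of edges that a $p$-random vertex set induces in a $k$-uniform hypergraph. No regularity, symmetry or lower bound on the density is assumed, and the deviation may be moderate or large. The formula is the naive mean-field variational problem corrected by a single Gaussian variable. It holds whenever the rate $q$ is much larger than $\log(1/p)$ and no $q$ pairs of vertices can carry a significant part of the deviation. Neither condition can be dropped. In this range we obtain a necessary and sufficient condition for the mean-field approximation. As one application, we prove this approximation for clique counts in random hypergraphs down to a polylogarithmic factor above the appearance threshold.
\end{abstract}
\maketitle

\section{Introduction}

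Form a random set $B_p\subseteq[N]$ by keeping each integer independently with probability $p$, and let $W_3$ count its $3$-term arithmetic progressions. How unlikely is the event $W_3\ge(1+\delta)\E W_3$? When $p$ and $\delta$ tend to $0$ there are three natural ways to bring it about. One may raise the density of the set slightly, one may let the progressions fluctuate as if they were independent, or one may plant an interval. The logarithmic costs are asymptotically
\[
3\delta^2pN/56,\qquad \delta^2p^3N^2/8\qquad\text{and}\qquad \delta^{1/2}p^{3/2}N\log(1/p),
\]
and they define the \emph{normal}, \emph{Poisson} and \emph{localised} regimes. Parts of this picture were established by Warnke~\cite{W}, by Bhattacharya, Ganguly, Shao and Zhao~\cite{BGSZ} and by Griffiths, Koch and Secco~\cite{GKS}. Harel, Mousset and Samotij~\cite{HMS,HMS2} proved that the cheapest strategy gives the true rate, for progressions of any length, away from the borders between the regimes.

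Much less is known once the progressions are replaced by the edges of another hypergraph. The results of~\cite{GKS} and~\cite{FGSS} give the normal rate in part of the moderate range, under conditions on degrees and codegrees. The theory of nonlinear large deviations~\cite{CD,Eld,Aug} reduces the question to an optimisation over product measures, the \emph{naive mean-field} problem. However, it usually requires a density far above the optimal one, and its conclusion is false in the Poisson regime. The method of~\cite{HMS} can reach optimal densities in the localised regime, but it needs an enumeration, called entropic stability, to be carried out for each family of hypergraphs. Moment inequalities such as those of~\cite{AL,Mel} are very general but lose constant factors. Our aim is one asymptotically exact formula which applies to arbitrary hypergraphs and contains all three strategies.

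\head{Deviations for a general hypergraph}

Let $\HH$ be a non-empty $k$-uniform hypergraph on $[N]$, where $k\ge2$, with positive edge weights $w_e$, and let $0<p\le1/2$. Set
\[
f(x):=\sum_{e\in\HH}w_e\prod_{i\in e}x_i ,
\]
so that $X:=e(\HH[B_p])$ is the value of $f$ at the indicator vector of $B_p$. We identify $p$ with the constant vector, and write $\mu:=f(p)=\E X$, $D:=X-\mu$ and
\[
r(a):=-\log\PP(D\ge a).
\]
For $T\subseteq[N]$ let $f_T:=\sum_{e\supseteq T}w_ep^{k-|T|}$, and put $v:=p(1-p)$. Then $\Var X=\sum_{T\ne\emptyset}v^{|T|}f_T^2$. We shall need the \emph{nonlinear part} of this variance,
\[
\sigma^2:=\sum_{|T|\ge2}v^{|T|}f_T^2 .
\]
Let $\kl(x,p):=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}$, and for $u\in[-p,1-p]^N$ let $I(u):=\sum_i\kl(p+u_i,p)$. Our formula for the rate is
\begin{equation}\label{eq:Psi}
\Psi(a):=\min\Big\{I(u)+\frac{s^2}{2}\ :\ u\in[-p,1-p]^N,\ s\ge0,\ f(p+u)+\sigma s\ge\mu+a\Big\}.
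\end{equation}
The mean-field rate $\Phi(a)$ is the same minimum with $s=0$. For progressions, a small $u$ gives the normal strategy, the variable $s$ gives the Poisson strategy, and $u=(1-p)1_S$, with $S$ an interval, gives the localised one.

Only one parameter of $\HH$ enters our hypothesis. For $S\subseteq[N]$ let
\[
c_S(i,j):=\sum_{e\supseteq\{i,j\}}w_e\,p^{|e\setminus(S\cup\{i,j\})|}
\]
be the expected codegree of $i$ and $j$ in $\HH[B_p]$, given that $S\cup\{i,j\}\subseteq B_p$. Define
\[
\Pi(q):=q\max_{|T|\ge2}f_T\,+\,\max_{S,\cP}\sum_{\{i,j\}\in\cP}c_S(i,j),
\]
where $S$ ranges over sets of at most $q\log N$ vertices and $\cP$ over sets of at most $q$ pairs. Thus $\Pi(q)$ measures how many edges can pass through $q$ pairs. If $\Delta_j$ denotes the largest total weight of edges containing a given $j$-set, then always
\begin{equation}\label{eq:crude}
\Pi(q)\le2q\Delta_2 .
\end{equation}

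\begin{theorem}\label{thm:main}
For all $k\ge2$ and $\eps\in(0,1)$ there is a constant $K$ with the following property. Let $\HH$ be a weighted $k$-uniform hypergraph, let $0<p\le1/2$, let $a>0$ and put $q:=\Psi(a)$. If
\[
q\ge K\log(1/p)\qquad\text{and}\qquad\Pi(q)\le a/K,
\]
then
\[
r\big((1-\eps)a\big)\,<\,\Psi(a)\,<\,r\big((1+\eps)a\big).
\]
\end{theorem}

Call a sequence of triples $(\HH,p,a)$ \emph{admissible} if $\Psi(a)\gg\log(1/p)$ and $\Pi(\Psi(a))\ll a$. For such a sequence, the deviation which has probability $e^{-\Psi(a)}$ is $(1+o(1))a$.

\begin{remark}
Both hypotheses are needed. Let $p\to0$. If $\HH$ is a matching and $a=\mu\gg\log(1/p)$, then $\Psi(a)\sim\mu/2$ and $\Pi(\Psi(a))=O(a)$, whereas $r(a)\sim(2\log2-1)\mu$. If $\HH$ is a large enough star graph and $a=pN/2$, then $\Psi(a)\le(1/2+o(1))\log(1/p)$, whereas $r(a)\sim\log(1/p)$. In particular, the theorem does not cover Poisson deviations of the order of the mean. For subgraph counts beyond the mean-field range see~\cite{CHMS}.
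\end{remark}

The theorem also shows when the Gaussian correction may be omitted. The mean-field prediction for the deviation of probability $e^{-q}$ is $V_0(q):=\max\{f(p+u)-\mu:I(u)\le q\}$.

\begin{corollary}\label{cor:mf}
Let $(\HH,p,a)$ be admissible and let $q=\Psi(a)$. The mean-field prediction is asymptotically correct, that is $V_0(q)=(1+o(1))a$, if and only if $\sigma^2q\ll a^2$. This is always the case if $a=\Omega(\mu)$.
\end{corollary}

\head{The ideas behind Theorem~\ref{thm:main}}

We condition on the tail event and reveal the status of a small random sample of vertices, in several rounds. After round $j$ the conditional marginals of the other vertices define a vector $u^j$. The hypothesis on pairs implies that a sample determines all large degrees in $\HH[B_p]$. This lets us replace the arguments of $f$, one at a time, by the vectors from successive rounds. The average of these vectors is the $u$ in~\eqref{eq:Psi}. A sample cannot predict the small degrees, but these drive a martingale with small increments and quadratic variation at most about $\sigma^2$. Only the entropy not already spent on $u^j$ is available to move this martingale, which is why the two costs add.

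Conditioning on a random set of coordinates to reduce correlations is a known device; see Jain, Koehler and Risteski~\cite{JKR}. Kozma and Samotij~\cite{KS} used conditioning and relative entropy to prove a general mean-field theorem for \emph{lower} tails, where Harris's inequality bounds every conditional marginal by $p$. For lower tails beyond that range see~\cite{JPPS,KP}. No such bound holds for upper tails, and this is what allows localisation. Estimating degrees from a small subset is in the spirit of the enumeration arguments in~\cite{HMS}, and truncated martingales were applied to these questions in~\cite{GKS,HMS2}.

\head{Back to arithmetic structures}

The hypothesis of Theorem~\ref{thm:main} is usually easy to check.

\begin{corollary}\label{cor:arith}
A sequence $(\HH,p,a)$ with $\HH$ unweighted is admissible in each of the following cases.
\begin{enumerate}
\item[(i)] $\Delta_2=O(1)$ and $\log(1/p)\ll\Psi(a)\ll a$. The last condition is automatic if $a\ll\mu$.
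\item[(ii)] For some fixed $2\le r\le k$ and $C$ we have $\Delta_r\le C$, each interval $[n]$ with $C\le n\le N$ spans at least $n^r/C$ edges, and $(\log N)^{2r}\ll\Psi(a)\le CpN$.
\end{enumerate}
\end{corollary}

Part (i) covers all moderate deviations of rate $\gg\log(1/p)$ in every hypergraph with bounded codegrees, including the borders between regimes. For progressions and $a=\Theta(\mu)$ it applies as soon as $\mu\gg(\log N)^2$, which is the threshold for localisation found in~\cite{HMS}. Part (ii) includes the Sidon equation $x+y=z+w$ considered in~\cite{GKS}.

\head{Subhypergraph counts}

Fix $r\ge2$ and an $r$-uniform hypergraph $F$ with no isolated vertices and maximum degree $\Delta\ge2$. Let $X$ count the copies of $F$ in the random hypergraph $G^{(r)}(n,p)$. Cook, Dembo and Pham~\cite{CDP} proved the mean-field approximation for $p$ above roughly $n^{-1/\Delta'}$, where $\Delta'\le\Delta+1$ is a parameter of $F$ which equals $\Delta+1$ for cliques. Liu and Zhao~\cite{LZ} solved the variational problem for cliques when $n^{-1/\Delta}\ll p\ll1$. For graphs more is known; see~\cite{HMS,BB,BK,CHMS}. To our knowledge the following is new for $r\ge3$.

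\begin{corollary}\label{cor:sub}
There is $C=C(F)$ with the following property. Let $p\to0$, and suppose that
\begin{enumerate}
\item[(a)] $np^\Delta\ge(\log n)^C$, or
\item[(b)] $F$ is the clique on $m>r$ vertices and $n^rp^\Delta\ge(\log n)^C$.
\end{enumerate}
Then for fixed $\delta>0$ and $\eps\in(0,1)$, and all large $n$,
\[
\Phi\big((1-\eps)\delta\mu\big)\le-\log\PP\big(X\ge(1+\delta)\mu\big)\le\Phi\big((1+\eps)\delta\mu\big).
\]
If {\rm(b)} holds and $np^\Delta\to0$, then
\[
-\log\PP\big(X\ge(1+\delta)\mu\big)=(1+o(1))\,\frac{\delta^{r/m}}{r!}\,n^rp^\Delta\log(1/p).
\]
\end{corollary}

Cliques appear when $n^rp^\Delta$ has order $1$, so (b) is optimal up to the logarithmic factor.

\head{Notation}

We write $\ell:=\log(1/p)$, $\xi$ for the indicator vector of $B_p$, and $y:=\xi-p$. For a vector $x$ we put $x_T:=\prod_{i\in T}x_i$, and $|x|$ is taken coordinatewise. We abbreviate $f_{\{i\}}$ to $f_i$. The $L^q(\PP)$ norm is $\|\cdot\|_q$. Before Section~\ref{sec:appl}, implicit constants depend only on $k$ unless a subscript indicates otherwise.

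\head{Overview of the paper}

Section~\ref{sec:tools} collects tools. Section~\ref{sec:good} defines a very likely event on which degrees and codegrees are under control. Section~\ref{sec:sample} shows that degrees can be estimated from a sample, and Section~\ref{sec:var} treats the quadratic variation. These are combined in Section~\ref{sec:approx} to bound the deviation from above. Section~\ref{sec:main} gives the matching construction and proves Theorem~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:appl}.

\section{Preliminaries and tools}\label{sec:tools}

\subsection{The variational problem}

For $-p\le t\le1-p$ and $x,m\in[0,1]$ we have
\begin{gather}
\frac{t^2}{v}\ge\kl(p+t,p)\ge\kl(p+|t|,p)\ge\frac{|t|}2\log\Big(1+\frac{|t|}p\Big)\ge\frac{t^2}{2(p+|t|)},\label{eq:kl}\\
\kl(m,x)\ge\frac{(m-x)^2}{2(v+|x-p|+|m-p|)}.\label{eq:kl2}
\end{gather}
The first inequality is the usual $\chi^2$ bound. The second, and~\eqref{eq:kl2}, hold because $\kl(m,x)$ has second derivative $1/(m(1-m))$ in $m$. The third follows from $\kl(p+t,p)\ge(p+t)\log(1+t/p)-t$.

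We work with the inverse function of $\Psi$, namely
\[
V(q):=\max\{f(p+u)-\mu+\sigma s\ :\ I(u)+s^2/2\le q\}.
\]
As $\sigma>0$, it is strictly increasing. As $f$ is increasing, the maximum is attained with $u\ge0$. We expand
\[
f(p+u)-\mu=\sum_{T\neq\emptyset}f_Tu_T=\sum_{d=1}^kA_d(u,\dots,u),
\]
where $A_d$ is the symmetric $d$-linear form with entries $f_{\{i_1,\dots,i_d\}}/d!$ for distinct indices and $0$ otherwise. These entries are non-negative and $I$ is convex, so dividing $(u,s)$ by $\rho$ gives
\begin{equation}\label{eq:Vdouble}
V(\rho q)\le\rho^kV(q)\quad\text{and}\quad V_0(\rho q)\le\rho^kV_0(q)\qquad(\rho\ge1).
\end{equation}
Similarly, if $q\ge2k$, $|S|\le Kq\log N$ and $|\cP|\le Kq$, then
\begin{equation}\label{eq:Pidouble}
\sum_{\{i,j\}\in\cP}c_S(i,j)=O_K(\Pi(q)).
\end{equation}
Indeed, split $\cP$ into $O_K(1)$ parts of size at most $q$, and $S$ into $O_K(1)$ parts of size at most $(q\log N)/k$. Then $c_S\le\sum_{S'}c_{S'}$, where $S'$ runs over unions of at most $k$ parts. In particular $\Pi(Kq)=O_K(\Pi(q))$.

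Given $q$, set
\[
U:=\{u\in[0,1-p]^N:I(u)\le q\}\qquad\text{and}\qquad\kappa(u):=\max\{1,I(u)/q\}.
\]
By~\eqref{eq:kl} and convexity, $|u|/\kappa(u)\in U$ for every $u\in[-p,1-p]^N$.

\begin{lemma}\label{lem:dual}
If $g\in[0,\infty)^N$ and $\langle u,g\rangle\le Z$ for all $u\in U$, then
\[
\sum_ip\,g_i\min\{g_i,4Z/q\}\le4Z^2/q .
\]
\end{lemma}

\begin{proof}
We may assume $Z>0$. Let $u_i:=p\min\{qg_i/(4Z),1\}$. Then $I(u)\le2\sum_iu_i^2/p\le q\langle u,g\rangle/(2Z)$. Since $\langle u,g\rangle\le Z\kappa(u)$, we get $I(u)\le q\kappa(u)/2$. Hence $u\in U$, and $\langle u,g\rangle\le Z$ is the required inequality.
\end{proof}

\subsection{Martingale representation}

Given a linear order $\prec$ on $[N]$, let $g_i$ be the value of $\partial_if$ at the point which agrees with $\xi$ before $i$ and equals $p$ elsewhere. Writing $T\prec i$ if all elements of $T$ precede $i$, we have
\begin{equation}\label{eq:mart}
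g_i=\sum_{T\prec i}f_{T\cup\{i\}}\,y_T,\qquad D=\sum_iy_ig_i,\qquad\E g_i=f_i,\qquad\sum_iv\Var g_i=\sigma^2 .
\end{equation}
Each $g_i$ is a polynomial in $\xi$ with non-negative coefficients, and $0\le g_i\le\partial_if(p+|y|)$. We also record Euler's identity
\begin{equation}\label{eq:euler}
\sum_iz_i\,\partial_{ij}f(z)=(k-1)\,\partial_jf(z).
\end{equation}

\subsection{Probability inequalities}

We use four known results.

\emph{Decoupling}~\cite[Theorem 3.1.1]{dlPG}. Let $A$ be a symmetric $d$-linear map into a normed space, whose entries vanish when two indices coincide. For $q\ge1$, the $L^q$ norms of $A(y,\dots,y)$ and $A(y^{(1)},\dots,y^{(d)})$ agree up to a factor depending only on $d$. Here the $y^{(j)}$ are independent copies of $y$. Moreover~\cite[Proposition 1.2]{AL}, each homogeneous part of a multilinear polynomial $Y$ of degree $d$ in $y$ has $L^q$ norm $O_d(\|Y\|_q)$.

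\emph{The Hoffmann-J\o rgensen inequality}~\cite[Proposition 6.8]{LT}. If $Y$ is a sum of independent symmetric variables bounded by $c$, and $\PP(|Y|>t)\le(8\cdot3^n)^{-1}$, then $\E|Y|^n\le2(3c)^n+2(3t)^n$.

\emph{McDiarmid's inequality}~\cite{McD}. If $Y$ is a function of independent variables, and changing the $j$th of them changes $Y$ by at most $c_j$, then $\PP(|Y-\E Y|\ge t)\le2\exp(-2t^2/\sum_jc_j^2)$.

\emph{The moment bound of Janson and Ruci\'nski}~\cite{JR}. If $Y$ is a polynomial in $\xi$ of degree at most $k$ with non-negative coefficients, then expanding $Y^n$ into monomials gives
\begin{equation}\label{eq:JR}
\E Y^{n+1}\le\E Y^n\cdot\max_{|S|\le kn}\E[Y\mid S\subseteq B_p].
\end{equation}

\section{Moment bounds and a good event}\label{sec:good}

In Sections~\ref{sec:good}--\ref{sec:main} we consider a sequence of triples $(\HH,p,q)$ such that
\begin{equation}\label{eq:standing}
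q\gg\ell\qquad\text{and}\qquad\Pi:=\Pi(q)\ll b:=V(q)+\|D\|_q .
\end{equation}
Errors will be measured against $b$. Only at the end do we show that $b=O(V(q))$. We set
\[
\tau:=(\Pi/b)^{1/4}=o(1)\qquad\text{and}\qquad L:=\tau^2b/q .
\]
Let $\cZ(\xi)$ be the set of vectors $p+|y|+u^1+\dots+u^k$ with $u^1,\dots,u^k\in U$, and let
\[
Z(\xi):=\max\Big\{\sum_iu_i\,\partial_if(z)\ :\ u\in U,\ z\in\cZ(\xi)\Big\}.
\]

\begin{prop}\label{prop:good}
We have $\|Z\|_{2q}=O(b)$. Furthermore, there are a constant $C_0=C_0(k)$ and an event $\G$ of probability at least $1-e^{-2q}$ on which the following hold.
\begin{enumerate}
\item[(i)] $Z\le C_0b$, and $|A_d(y,\dots,y)|\le C_0b$ for all $d$.
\item[(ii)] For every $z\in\cZ(\xi)$, those values $\partial_{ij}f(z)$ which exceed $C_0\Pi/q$ have sum at most $C_0\Pi$.
\end{enumerate}
\end{prop}

The proof uses a lemma about general polynomials.

\begin{lemma}\label{lem:mom}
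Let $q\ge\max\{2,\ell\}$, and let $Y$ be a multilinear polynomial of degree at most $2k$ in $y$. Let $A$ be the symmetric $d$-linear form associated with its part of degree $d$. Then $\|Y\|_{2q}=O(\|Y\|_q)$, and for $0\le t\le d$,
\[
\Big\|\max_{u^1,\dots,u^t\in U}|A(u^1,\dots,u^t,y,\dots,y)|\Big\|_q=O(\|Y\|_q).
\]
\end{lemma}

\begin{proof}
Suppose first that $Y=\langle c,y\rangle$. By Jensen's inequality, deleting terms does not increase $\|Y\|_q$. As $\|y_i\|_q\ge(1-p)p^{1/q}\ge1/(2e)$, it follows that $\max_i|c_i|\le2e\|Y\|_q$. Multiplying the terms by independent random signs changes $L^q$ norms by a factor of at most $2$. The Hoffmann-J\o rgensen inequality with $n=2q$, together with Markov's inequality, now gives $\|Y\|_{2q}=O(\|Y\|_q)$.

Next we show that $|\langle c,u\rangle|=O(\|Y\|_q)$ for $u\in U$. We may assume that $c\ge0$ and that $\beta:=\langle c,u\rangle\ge100\|Y\|_q>0$. Under the product measure with marginals $p+u$, the variable $Y$ has mean $\beta$ and variance at most
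\[
\sum_ic_i^2(p+u_i)\le2\|Y\|_q^2+2e\beta\|Y\|_q .
\]
So $Y\ge\beta/2$ has probability at least $1/2$ under that measure, whose entropy relative to $\PP$ is at most $q$. The data processing inequality gives $\PP(Y\ge\beta/2)\ge e^{-2(q+1)}$, and hence $\beta=O(\|Y\|_q)$.

For general $Y$, decoupling allows us to work with $A(y^{(1)},\dots,y^{(d)})$. The first claim follows by applying the linear case to one argument at a time, using Minkowski's integral inequality to exchange the $L^q$ and $L^{2q}$ norms. For the second, regard the maximum as a norm and decouple the last $d-t$ arguments. Condition on these arguments and fix maximising vectors $u^1,\dots,u^t$. By the linear case we may replace them in turn by $y^{(1)},\dots,y^{(t)}$, taking an $L^q$ norm each time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Since $|y|\le y+2p$, each $z\in\cZ(\xi)$ satisfies $z\le3(p+x)$, where $x=(y+u^1+\dots+u^k)/3$. By homogeneity,
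\[
\sum_iu_i\,\partial_if(z)\le3^{k-1}\sum_dd\,A_d(u,x,\dots,x).
\]
Expanding, and applying Lemma~\ref{lem:mom} with $2q$ in place of $q$, gives $\|Z\|_{2q}=O(\|D\|_{2q})=O(b)$. The same bound holds for $A_d(y,\dots,y)$. By Markov's inequality, (i) fails with probability at most $e^{-3q}$ if $C_0$ is large.

For (ii) it suffices to show that, with probability at least $1-e^{-3q}$, we have $\sum_{\cP}\partial_{ij}f(z)=O(\Pi)$ for all $z\in\cZ(\xi)$ and all sets $\cP$ of at most $q$ pairs. Indeed, for large $C_0$ this implies that fewer than $\lfloor q\rfloor$ values exceed $C_0\Pi/q$.

By~\eqref{eq:kl}, the coordinates of any $u\in U$ that exceed $p$ have sum at most $4q$. Hence $z\le(k+2)(p+\xi+\nu)$ for some $\nu\in[0,1]^N$ with $\sum_i\nu_i\le4q$. Let $R$ contain each $i$ independently with probability $\nu_i$. For $|T|\le k$, the probability that $T\subseteq R$ and $|R|\le9q$ is at least $\nu_T/2$, by Markov's inequality. Therefore
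\[
\sum_{\cP}\partial_{ij}f(z)=O\Big(\max_{|R|\le9q}Y_{R,\cP}\Big),\qquad\text{where }\ Y_{R,\cP}:=\sum_{\cP}\partial_{ij}f(p+\xi+1_R).
\]
There are $N^{O(q)}$ choices of $(R,\cP)$, and $\E[Y_{R,\cP}\mid S\subseteq B_p]\le3^k\sum_\cP c_{S\cup R}(i,j)$. Let $n=\lceil Kq\log N\rceil$, with $K=K(k)$ large. By~\eqref{eq:JR} and~\eqref{eq:Pidouble} we have $\|Y_{R,\cP}\|_n=O(\Pi)$. Markov's inequality and a union bound complete the proof.
\end{proof}

\section{Understanding degrees in terms of a sample}\label{sec:sample}

Fix $\eta\in(0,1/2]$, put $\gamma:=(1-\eta)/\eta$, and let $R$ contain each vertex independently with probability $\eta$. For every $T$, the variables $1_{T\cap R=\emptyset}$ and $\gamma^{|T|}1_{T\subseteq R}$ have the same mean. So sums over sets outside $R$ may be estimated from the sets inside $R$. The next proposition bounds the error. It is important that the vector $u$ is allowed to depend on $R$.

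\begin{prop}\label{prop:sample}
Fix $\xi\in\G$ and $z\in\cZ(\xi)$. Let real numbers $a_{i,T}$, where $i\notin T$ and $|T|<k$, satisfy
\[
G_i:=\sum_T|a_{i,T}|\le\partial_if(z)\qquad\text{and}\qquad\sum_{T\ni j}|a_{i,T}|\le\partial_{ij}f(z)
\]
for all $i,j$. Put $Y_i:=\sum_Ta_{i,T}\big(1_{T\cap R=\emptyset}-\gamma^{|T|}1_{T\subseteq R}\big)$. Then every function $u=u(R)$ with values in $[-p,1-p]^N$ satisfies
\[
\E\sum_i|u_i||Y_i|=O_\eta\bigg(\E\kappa(u)\cdot\Big(\Pi b+\Pi\sum_ipG_i\Big)^{1/2}\bigg).
\]
\end{prop}

\begin{proof}
Delete every term $a_{i,T}$ for which some $j\in T$ has $\partial_{ij}f(z)>C_0\Pi/q$. By Proposition~\ref{prop:good}(ii) this changes the left-hand side by $O_\eta(\Pi)$, which is within the stated bound.

Now $Y_i$ has mean zero. Changing the status of $j$ changes it by $O_\eta(c_{ij})$, where $c_{ij}:=\sum_{T\ni j}|a_{i,T}|\le C_0\Pi/q$ and $\sum_jc_{ij}\le kG_i$. By McDiarmid's inequality we may write $|Y_i|=\beta_it_i$, where $\beta_i$ is a constant with $\beta_i^2=O_\eta(G_i\Pi/q)$, and $\E\exp(t_i^2)\le2$.

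We claim that
\[
u_i^2t_i^2\le4\kl(p+u_i,p)\big(|u_i|+p\exp(t_i^2)\big).
\]
If $|u_i|\le p\exp(t_i^2/2)$, then~\eqref{eq:kl} gives $u_i^2\le4p\exp(t_i^2/2)\kl(p+u_i,p)$, and we use $t_i^2\le\exp(t_i^2/2)$. Otherwise~\eqref{eq:kl} gives $\kl(p+u_i,p)\ge|u_i|t_i^2/4$. This proves the claim. By the Cauchy--Schwarz inequality,
\[
\Big(\E\sum_i|u_i||Y_i|\Big)^2\le4\,\E I(u)\cdot\sum_i\beta_i^2\big(\E|u_i|+2p\big).
\]
It remains to note that $I(u)\le q\kappa(u)$ and $\sum_i|u_i|G_i\le\kappa(u)Z\le C_0b\,\kappa(u)$.
\end{proof}

\section{The quadratic variation of the process}\label{sec:var}

We next show that truncated versions of the quadratic variation of the martingale~\eqref{eq:mart} are stable under a change of measure.

\begin{lemma}\label{lem:var}
Fix an order $\prec$, and let $W:=\sum_iv\,\varphi_i(g_i)$, where each $\varphi_i$ is $\Lambda$-Lipschitz on $[0,\infty)$. Let $\QQ$ be any law for $\xi$, and put $m_j:=\QQ(\xi_j=1\mid\xi_i:i\prec j)$. Then
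\[
\E_\QQ|W-\E_\PP W|\le k\Lambda\Big(\|D\|_2+\E_\QQ\sum_j|m_j-p|\,g_j\Big).
\]
\end{lemma}

\begin{proof}
Changing $\xi_j$ changes both $W$ and $W':=|W-\E_\PP W|$ by at most $\Lambda\sum_{i\succ j}p\,\partial_jg_i$. By~\eqref{eq:euler}, the $\PP$-expectation of this quantity, given the coordinates before $j$, is at most $k\Lambda g_j$. The Doob martingales under $\PP$ therefore give identities
\[
W=\E_\PP W+\sum_jy_jW_j\qquad\text{and}\qquad W'=\E_\PP W'+\sum_jy_jW'_j ,
\]
in which $W_j$ and $W'_j$ depend only on the coordinates before $j$, and $|W_j|,|W'_j|\le k\Lambda g_j$. The first identity gives
\[
\E_\PP W'\le(\Var W)^{1/2}\le k\Lambda\Big(\sum_jv\,\E_\PP g_j^2\Big)^{1/2}=k\Lambda\|D\|_2 .
\]
Now take the $\QQ$-expectation of the second.
\end{proof}

\section{Approximating $D$ by a product measure and a Gaussian}\label{sec:approx}

This section contains the main step of the proof.

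\begin{prop}\label{prop:upper}
Assume~\eqref{eq:standing}. If $\PP(D\ge a)\ge e^{-q}$, then $a\le V(q)+o(b)$.
\end{prop}

Fix $\eps\in(0,1/2)$, and set $M:=\lceil1/\eps\rceil\lceil4C_0/\eps\rceil^k$ and $\eta:=\eps/M$. Let $\QQ$ be $\PP$ conditioned on $\{D\ge a\}\cap\G$, so that $d\QQ/d\PP\le e^{q+1}$. Throughout this section $\xi$ has law $\QQ$.

Let $R_1,\dots,R_M$ be $\eta$-random subsets of $[N]$, independent of each other and of $\xi$. Put $\Omega_0:=[N]$ and $\Omega_j:=\Omega_{j-1}\setminus R_j$. Let $\F_j$ be generated by $R_1,\dots,R_j$ and the values $\xi_i$ with $i\notin\Omega_j$. With $\gamma=(1-\eta)/\eta$, define
\[
y^j:=y\,1_{\Omega_j},\qquad\hat y^j:=\gamma\,y^{j-1}1_{R_j},\qquad u^j:=\E[y^j\mid\F_j].
\]
Note that $\hat y^j$ is $\F_j$-measurable.

Let $q_j$ be the entropy, relative to $\PP$, of the conditional law of $(\xi_i)_{i\in\Omega_j}$ given $\F_j$. By superadditivity, $I(u^j)\le q_j$. This conditional law has density at most $e^{q+1}/\lambda_j$, where $\lambda_j$ is the ratio of the $\QQ$- and $\PP$-probabilities of the revealed values. The event $\lambda_j\le e^{-t}$ has probability at most $e^{-t}$. Since $M$ is fixed and $q\to\infty$, it follows that
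\begin{equation}\label{eq:rho}
\rho:=\max\{1,q_1/q,\dots,q_M/q\}\qquad\text{satisfies}\qquad\E\rho^{k+1}=1+o(1).
\end{equation}
As $\kappa(u^j)\le\rho$, Proposition~\ref{prop:good}(i) gives, for $1\le t\le d$ and any indices,
\begin{equation}\label{eq:mass}
|A_d(u^{j_1},\dots,u^{j_t},y^j,\dots,y^j)|\le\rho^kZ\le C_0\rho^kb .
\end{equation}

Set $\alpha_{d,j}:=\E A_d(u^j,y^j,\dots,y^j)$. We first show that $\sum_d\alpha_{d,j}$ is achieved by a random product measure, and then that the rest of the deviation is Gaussian.

\begin{lemma}\label{lem:product}
There is a non-empty set $J\subseteq[M]$ such that $\bar u:=|J|^{-1}\sum_{j\in J}u^j$ satisfies
\[
\sum_d\alpha_{d,j}=\E f(p+\bar u)-\mu+O(\eps b)\qquad\text{for all }j\in J .
\]
\end{lemma}

\begin{proof}
Let $1\le t<d$ and $j_1<\dots<j_t<j$. Write $A':=A_d(u^{j_1},\dots,u^{j_t},\cdot,\dots,\cdot)$. This form is $\F_{j_t}$-measurable and vanishes on repeated indices. Therefore
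\begin{align*}
(1-\eta)^{(j-j_t)(d-t)}\,\E A'(y^{j_t},\dots,y^{j_t})&=\E A'(y^j,y^j,\dots,y^j)\\
&=\E A'(y^j,\hat y^j,\dots,\hat y^j)\\
&=\E A'(u^j,\hat y^j,\dots,\hat y^j)\\
&=\E A'(u^j,y^j,\dots,y^j)+o(b).
\end{align*}
The first two equalities come from averaging over $R_{j_t+1},\dots,R_j$, and the third from conditioning on $\F_j$.

For the fourth, condition on $\xi$ and $R_1,\dots,R_{j-1}$. Divide each of $u^{j_1},\dots,u^{j_t}$ by its value of $\kappa$, and put $z:=p+|y|+|u^{j_1}|+\dots+|u^{j_t}|\in\cZ(\xi)$. Let $a_{i,T}$ be the term corresponding to $T$ in the expansion of $A'(e_i,y^{j-1},\dots,y^{j-1})$, where $e_i$ is the $i$th unit vector. These numbers satisfy the hypotheses of Proposition~\ref{prop:sample}, and with $R=R_j$ the difference to be bounded is $\sum_iu^j_iY_i$. Since $t\ge1$, identity~\eqref{eq:euler} gives
\[
\sum_ipG_i\le\sum_{i,i'}p\,|u^{j_1}_{i'}|\,\partial_{ii'}f(z)\le kZ=O(b).
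\]
After undoing the normalisation, the error is $O_\eta(\E\rho^{k+1}\sqrt{\Pi b})=o(b)$, as claimed.

The power of $1-\eta$ above is $1-O(\eps)$. Iterating and using~\eqref{eq:mass}, we obtain
\begin{equation}\label{eq:chain}
\alpha_{d,j_1}=\E A_d(u^{j_1},\dots,u^{j_d})+O(\eps b)\qquad\text{whenever }j_1<\dots<j_d .
\end{equation}
Also $|\alpha_{d,j}|\le2C_0b$. By the pigeonhole principle there is $J\subseteq[M]$ with $|J|\ge1/\eps$ such that $|\alpha_{d,j}-\alpha_{d,j'}|\le\eps b$ for all $d$ and all $j,j'\in J$.

Now $\E A_d(\bar u,\dots,\bar u)$ is the average of $\E A_d(u^{j_1},\dots,u^{j_d})$ over $J^d$. A proportion $O(\eps)$ of the tuples have a repeated entry, and they contribute $O(\eps b)$ by~\eqref{eq:mass}. As $A_d$ is symmetric,~\eqref{eq:chain} applies to all the others. Summing over $d$ proves the lemma.
\end{proof}

Define $s_j\ge0$ by $I(u^j)+s_j^2/2=q_j$.

\begin{lemma}\label{lem:gauss}
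For every $j\in[M]$ we have $\E D\le\sum_d\alpha_{d,j}+\sigma\,\E s_j+O(\eps b)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:good}(i),
\[
\E f(p+y^j)-\mu=\sum_d(1-\eta)^{jd}\,\E A_d(y,\dots,y)=\E D+O(\eps b).
\]
Let $\prec$ be an independent uniformly random order on $[N]$. In this proof we write
\[
g_i:=\sum_{T\prec i}f_{T\cup\{i\}}\,y^j_T\qquad\text{and}\qquad\hat g_i:=\sum_{T\prec i}f_{T\cup\{i\}}\,\hat y^j_T .
\]
For $i\in\Omega_j$, this $g_i$ is the variable of~\eqref{eq:mart} for an order which lists $\Omega_j$ first, according to $\prec$. For such $i$ put $x_i:=p+u^j_i$, and let $m_i$ be the conditional probability that $\xi_i=1$ given $\F_j$, $\prec$ and the coordinates before $i$. For $i\notin\Omega_j$ put $x_i=m_i=p$. The chain rule for relative entropy gives
\begin{equation}\label{eq:chainrule}
\E[I(m-p)\mid\F_j]=q_j\qquad\text{and}\qquad\E\Big[\sum_i\kl(m_i,x_i)\Bigm|\F_j\Big]=q_j-I(u^j)=\frac{s_j^2}2 .
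\end{equation}
We have $f(p+y^j)-\mu=\sum_iy^j_ig_i$. Moreover $T\prec i$ has probability $1/(|T|+1)$, so that $\E\sum_iu^j_ig_i=\sum_d\alpha_{d,j}$. Hence
\[
\E f(p+y^j)-\mu=\sum_d\alpha_{d,j}+\E\sum_i(m_i-x_i)g_i .
\]

Since $\E[m_i\mid\F_j,\prec]=x_i$, in the last sum we may subtract from $g_i$ any quantity determined by $\F_j$ and $\prec$. We subtract
\[
g_i^*:=\begin{cases}\hat g_i&\text{if }\hat g_i>L/2,\\ \min\{f_i,L\}&\text{otherwise.}\end{cases}
\]
Put $h_i:=\min\{g_i,L\}-\min\{f_i,L\}$, and call $i$ \emph{heavy} if $\partial_if(p+|y|)\ge L/(2\gamma^k)$. If $i$ is not heavy, then $\hat g_i\le L/2$ and $g_i\le L$, so $g_i-g_i^*=h_i$. For any $i$ with $\hat g_i\le L/2$ we have $(g_i-L)_+\le|g_i-\hat g_i|$. So in all cases
\[
|g_i-g_i^*|\le|h_i|+|g_i-\hat g_i|\,1_{i\text{ heavy}} .
\]
We treat the two terms separately.

For the heavy vertices, condition on $\xi$, $\prec$ and $R_1,\dots,R_{j-1}$. Apply Proposition~\ref{prop:sample} with $z=p+|y|$, taking $a_{i,T}=f_{T\cup\{i\}}y^{j-1}_T$ if $i$ is heavy and $T\prec i$, and $a_{i,T}=0$ otherwise. Lemma~\ref{lem:dual}, applied to $\nabla f(z)$ with the bound $C_0b$, gives $\sum_ipG_i=O_\eta(b^2/(qL))=O_\eta(b/\tau^2)$. We use the proposition for both $m-p$ and $u^j$, each of which has $\E\kappa=O(1)$. Since $\Pi=\tau^4b$, we find that
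\[
\E\sum_{i\text{ heavy}}|m_i-x_i|\,|g_i-\hat g_i|=O_\eta(\tau b)=o(b).
\]

For the other term, put $W:=\sum_{i\in\Omega_j}vh_i^2$. Given $\Omega_j$ and $\prec$, the law of $\xi$ is still $\QQ$, and Lemma~\ref{lem:var} applies with $\Lambda=2L$. The expectation on the right of that lemma is $O(b)$, because $Z\le C_0b$ and $\QQ$ has relative entropy at most $q+1$. Also $\E_\PP W\le\sigma^2$ by~\eqref{eq:mart}. Thus $\E(W-\sigma^2)_+=O(Lb)$. Since $h_i^2\le L\,\partial_if(p+|y|)$, the variable
\[
W^*:=(W-\sigma^2)_++\sum_i\big(|x_i-p|+|m_i-p|\big)h_i^2
\]
also has mean $O(Lb)$. Now~\eqref{eq:kl2},~\eqref{eq:chainrule} and the Cauchy--Schwarz inequality give
\[
\E\Big[\sum_i|m_i-x_i||h_i|\Bigm|\F_j\Big]\le s_j\big(\sigma^2+\E[W^*\mid\F_j]\big)^{1/2}.
\]
As $\E s_j^2=O(q)$, the right-hand side has mean at most $\sigma\E s_j+O(\sqrt{qLb})=\sigma\E s_j+o(b)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
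Let $J$ and $\bar u$ be as in Lemma~\ref{lem:product}, and let $\bar s$ be the average of $s_j$ over $J$. By convexity, $I(\bar u)+\bar s^2/2\le\rho q$. Average Lemma~\ref{lem:gauss} over $J$, and then use~\eqref{eq:Vdouble} and~\eqref{eq:rho}. This gives
\[
a\le\E D\le\E\big[f(p+\bar u)-\mu+\sigma\bar s\big]+O(\eps b)\le\E V(\rho q)+O(\eps b)\le V(q)+O(\eps b).
\]
The implicit constant does not depend on $\eps$, and so the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

It remains to show that the strategies in~\eqref{eq:Psi} can be carried out simultaneously.

\begin{prop}\label{prop:lower}
Assume~\eqref{eq:standing}, and fix $\eps\in(0,1)$. Then
\[
\PP\big(D\ge V(q)-3\eps b\big)\ge e^{-(1+o(1))q}.
\]
\end{prop}

Let $u\in U$ and $s\ge0$ attain $V(q)$. We use the representation~\eqref{eq:mart} for the natural order. Let $\psi$ be the continuous function with $\psi(t)=t$ for $|t|\le L$ and $\psi(t)=0$ for $|t|\ge2L$, which is linear in between. In this section we set
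\[
J:=\{i:f_i\le\tau L,\ u_i\le\tau p\}\qquad\text{and}\qquad h_i:=\psi(g_i-f_i)\,1_{i\in J}.
\]
Lemma~\ref{lem:dual} applies to the vector $(f_i)$ with $Z=b$, and $\sigma\sqrt{2q}\le V(q)\le b$. Therefore
\begin{equation}\label{eq:second}
\sigma^2+\sum_{i\in J}v\,\E_\PP g_i^2=O(b^2/q).
\end{equation}

\begin{lemma}\label{lem:trunc}
We have $\sum_iv\,\E_\PP(g_i-f_i-h_i)^2=o(b^2/q)$.
\end{lemma}

\begin{proof}
For $|T|\ge2$ we have $f_T\le\Pi/q=\tau^2L$. So if $|S|\le2k$, then
\[
\E[g_i\mid S\subseteq B_p]\le\sum_{T\subseteq S\setminus\{i\}}f_{T\cup\{i\}}\le f_i+O(\tau^2L).
\]
By~\eqref{eq:JR}, $\Var g_i=O(\tau^2Lf_i)$ for all $i$, and $\E g_i^3=O(\tau L\,\E g_i^2)$ for $i\in J$.

Over the vertices with $f_i>\tau L$, Lemma~\ref{lem:dual} gives $\sum pf_i\le4b^2/(q\tau L)$. These vertices therefore contribute $O(\tau b^2/q)$. The other vertices outside $J$ have $u_i>\tau p$, so by~\eqref{eq:kl} there are at most $4q/(\tau^2p)$ of them. They contribute $O(\tau qL^2)=o(b^2/q)$. Finally, if $i\in J$ then $(g_i-f_i-h_i)^2\le g_i^2\,1_{g_i>L}\le g_i^3/L$. So $J$ contributes $O(\tau b^2/q)$, by~\eqref{eq:second}.
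\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
In this proof constants may depend on $\eps$. If $\sigma s\le\eps b$, replace $s$ by $0$. In either case $\lambda:=s/\sigma$ satisfies $\lambda\le2q/(\eps b)$, so that $\lambda L=o(1)$. Put $x:=p+u$. Let $\QQ$ be the law under which, given the earlier coordinates, $\xi_i=1$ with probability
\[
m_i:=x_i+\lambda vh_i .
\]
This is well defined, and $m_i=(1+o(1))x_i$ uniformly. Hence $\E_\QQ\xi_T=(1+o(1))x_T$ for $|T|\le2k$. We write $D=D_1+D_2$, where
\[
D_1:=\sum_i(\xi_i-m_i)g_i+\sum_iu_ig_i\qquad\text{and}\qquad D_2:=\lambda\sum_ivh_ig_i .
\]

\emph{The term $D_1$.} Under the product measure with marginals $x$, the sum $\sum_iu_ig_i$ has mean $f(x)-\mu$. It is a polynomial in $\xi$ with non-negative coefficients, so $\E_\QQ D_1=(1+o(1))(f(x)-\mu)$. Also $\E_\QQ D_1^2=O(\E_\QQ Y)$, where
\[
Y:=\Big(\sum_iu_ig_i\Big)^2+\sum_ix_ig_i^2 .
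\]
As $(1-p)e_i\in U$, we have $g_i\le2Z$. Lemma~\ref{lem:dual} then gives $\sum_ipg_i^2\le2Z^2$, and so $Y=O(Z^2)$. The polynomial $Y$ also has non-negative coefficients, so $\E_\QQ Y$ is at most twice its mean under the product measure with marginals $x$. By Lemma~\ref{lem:mom} with $t=d$, this mean is $O(\|Y\|_q)=O(\|Z\|_{2q}^2)=O(b^2)$. Cantelli's inequality now shows that
\begin{equation}\label{eq:D1}
\QQ\big(D_1\ge f(x)-\mu-\eps b\big)=\Omega(1).
\end{equation}

\emph{The term $D_2$.} Let $\Theta:=\E_\QQ\sum_i|m_i-p|g_i$, so that $\Theta\le O(b)+\lambda\,\E_\QQ\sum_iv|h_i|g_i$. As functions of $g_i$, the quantities $|h_i|g_i$, $h_ig_i$ and $h_i^2$ are $O(L)$-Lipschitz. Lemma~\ref{lem:var} and~\eqref{eq:second} give $\Theta\le O(b)+O(\lambda L)(b+\Theta)$, and so $\Theta=O(b)$.

By Lemma~\ref{lem:trunc},~\eqref{eq:second} and the Cauchy--Schwarz inequality, both $\sum_ivh_ig_i$ and $\sum_ivh_i^2$ have $\PP$-mean $\sigma^2+o(b^2/q)$. By Lemma~\ref{lem:var}, both are then equal to $\sigma^2+o(b^2/q)$ in $L^1(\QQ)$. In particular $D_2=\sigma s+o(b)$ in $L^1(\QQ)$.

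\emph{The cost.} For $i\in J$ let $\theta_i:=\log\frac{x_i(1-p)}{p(1-x_i)}=O(u_i/p)$. Then $\theta_i=O(\tau)$ and $\sum_{i\in J}v\theta_i^2=O(q)$. We have the identity
\[
I(m-p)=I(u)+\lambda\sum_{i\in J}v\theta_ih_i+\sum_{i\in J}\kl(m_i,x_i).
\]
The last sum is $(1+o(1))\lambda^2\sum_ivh_i^2/2$, which is $s^2/2+o(q)$ in $L^1(\QQ)$. The middle term has $\PP$-mean $o(q)$, by Lemma~\ref{lem:trunc} and the Cauchy--Schwarz inequality. By Lemma~\ref{lem:var} with $\Lambda=O(\lambda\tau)$, it is $o(q)$ in $L^1(\QQ)$.

The difference $\log(d\QQ/d\PP)-I(m-p)$ is the final value of a $\QQ$-martingale. The likelihood ratio at each step lies in $[0,1/p]$, and on this interval $t\log^2t=O(\ell)(t\log t-t+1)$. So the martingale has variance $O(\ell\,\E_\QQ I(m-p))=O(\ell q)=o(q^2)$. Hence $d\QQ/d\PP\le e^{(1+o(1))q}$ with $\QQ$-probability $1-o(1)$.

By~\eqref{eq:D1} and the estimate for $D_2$, this bound on the density holds together with $D\ge V(q)-3\eps b$ with $\QQ$-probability $\Omega(1)$. The proposition follows.
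\end{proof}

We can now put the two bounds together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If no $K$ works, then there is an admissible sequence of counterexamples. With $q=\Psi(a)$ we have $V(q)=a$, and~\eqref{eq:standing} holds.

We first show that $b=O(a)$. As $p\le1/2$, all moments of $y_i$ are non-negative, and hence so are all moments of $D=\sum_{T\ne\emptyset}f_Ty_T$. So an odd integer $n\in[q,q+2]$ satisfies $\E D_+^n\ge\E|D|^n/2$. The Paley--Zygmund inequality and Lemma~\ref{lem:mom} give
\[
\PP\big(D\ge\|D\|_q/2\big)\ge\frac{(\E|D|^n)^2}{16\,\E D^{2n}}\ge e^{-C_1q}
\]
for some $C_1=C_1(k)\ge1$. Replacing $q$ by $C_1q$ changes $\Pi$ and $b$ by at most constant factors, by~\eqref{eq:Vdouble},~\eqref{eq:Pidouble} and Lemma~\ref{lem:mom}. Proposition~\ref{prop:upper} therefore gives
\[
\|D\|_q/2\le V(C_1q)+o(b)=O(a)+o(\|D\|_q),
\]
and so $b=O(a)$.

Proposition~\ref{prop:upper} now shows that eventually $\PP(D\ge(1+\eps)a)<e^{-q}$. For the other bound, fix a small $\eps'>0$ and apply Proposition~\ref{prop:lower} with $(1-\eps')q$ and $\eps'$ in place of $q$ and $\eps$. Since $V((1-\eps')q)\ge(1-\eps')^ka$, we eventually have $\PP(D\ge(1-\eps)a)>e^{-q}$. This contradicts the choice of the sequence.
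\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The mean-field approximation}

\begin{proof}[Proof of Corollary~\ref{cor:mf}]
By~\eqref{eq:Vdouble}, for every $t\in(0,1)$,
\begin{equation}\label{eq:VV0}
(1-t)^kV_0(q)+\sigma\sqrt{2tq}\le V(q)\le V_0(q)+\sigma\sqrt{2q}.
\end{equation}
Recall that $V_0(q)\le V(q)=a$. The upper bound shows that $\sigma^2q\ll a^2$ is sufficient. Conversely, if $V_0(q)=(1+o(1))a$, then the lower bound gives $\sigma\sqrt{2q}\le(k\sqrt t+o(1))a$ for every fixed $t$. The last statement follows from
\begin{equation}\label{eq:sigmaPi}
\sigma^2q\le\Pi(q)\sum_Tp^{|T|}f_T=2^k\mu\,\Pi(q).
\end{equation}
\end{proof}

\subsection{Arithmetic structures}

\begin{proof}[Proof of Corollary~\ref{cor:arith}]
Admissibility in (i) follows from~\eqref{eq:crude}. As $\HH$ is unweighted, $\sigma^2\ge2^{-k}\mu$. So $\Psi(a)\le a^2/(2\sigma^2)=O(a^2/\mu)$, which is $o(a)$ if $a\ll\mu$.

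For (ii), let $q=\Psi(a)$. We have $\mu=\Theta(p^kN^r)$, and $\Delta_j=O(N^{r-j})$ for $j\le r$. Classify the edges through $i$ and $j$ by the number $t$ of their other vertices in $S$. For $|S|\le q\log N$ this gives
\[
c_S(i,j)=O\Big(|S|^{r-2}+\sum_{t<r-2}|S|^tN^{r-2-t}p^{k-2-t}\Big)=O\Big((\log N)^r\Big(q^{r-2}+\frac{\mu}{(pN)^2}\Big)\Big).
\]
The same bound holds for $f_T$ when $|T|\ge2$, because $f_T\le c_T(i,j)$ for distinct $i,j\in T$. On the other hand, planting an interval of length $\Theta(q/\ell)$ shows that $a=V(q)=\Omega((q/\ell)^r)$. Taking each $u_i$ to be a small constant multiple of $q/N$ shows that $a=\Omega(q\mu/(pN))$. As $\ell=O(\log N)$ and $q=O(pN)$, we conclude that $\Pi(q)/a=O((\log N)^{2r}/q)=o(1)$.
\end{proof}

\subsection{Subhypergraph counts}

Here the vertices of $\HH$ are the $r$-subsets of $[n]$, its edges are the copies of $F$, and $k=e(F)$. We view a vector indexed by $r$-sets as a symmetric function on $[n]^r$, which is zero on degenerate tuples. Norms and expectations below refer to the uniform measure.

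We use Finner's inequality~\cite{Fin}. Suppose that each function $\varphi_e\ge0$ depends only on the coordinates in a set $e$, and that weights $\omega_e\ge0$ sum to at most $1$ at each coordinate. Then $\E\prod_e\varphi_e\le\prod_e\|\varphi_e\|_{1/\omega_e}$.

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
Fix $\delta'>0$, and let $a:=\delta'\mu$ and $q:=\Phi(a)$. In case (a), plant all $r$-sets that meet a set of $O(np^\Delta)$ vertices. In case (b), plant a clique on $O(np^{\Delta/r})$ vertices. This shows that $q=O(n^rp^\Delta\ell)$. Conversely, $\|u\|_\Delta^\Delta=O(I(u)/n^r)$ by~\eqref{eq:kl}, and Finner's inequality gives $f(p+u)\le(1+o(1))\mu(1+\|u\|_\Delta/p)^k$. So $q=\Omega(n^rp^\Delta)\gg\ell$.

We claim that $\Pi(q)=o(\mu)$. Given $T$ with $2\le|T|\le k$, take $\lfloor q\rfloor$ images of $T$ under permutations of $[n]$, in which a fixed pair from $T$ has distinct images. Letting $S$ be their union shows that the first term of $\Pi(q)$ is at most twice the second.

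To bound the second term, add the members of the pairs in $\cP$ to $S$. Let $x$ equal $1$ on $S$ and $p$ elsewhere, so that $\|x\|_\Delta\le p(\log n)^{O(1)}$. In case (a), fix the two edges $e,e'$ of $F$ that are mapped to a pair in $\cP$. The indicator of this event has mean $O(q/n^{r+1})$. Give weight $1/\Delta$ to this indicator and to each edge other than $e$ and $e'$. Finner's inequality yields
\[
\sum_\cP c_S\le\mu\,p^{-2}\Big(\frac q{n^{r+1}}\Big)^{1/\Delta}(\log n)^{O(1)}\le\frac{\mu(\log n)^{O(1)}}{(np^\Delta)^{1/\Delta}} .
\]
In case (b), choose an $(r+1)$-set in the union of each pair in $\cP$. Every clique that we count contains a chosen set, and is counted $O(1)$ times. Give weight $r/\Delta$ to the indicator of the chosen sets, weight $0$ to the $r+1$ edges inside that set, and weight $1/\Delta$ to the other edges. This yields
\[
\sum_\cP c_S\le\mu\,p^{-r-1}\Big(\frac q{n^{r+1}}\Big)^{r/\Delta}(\log n)^{O(1)}\le\frac{\mu(\log n)^{O(1)}}{(n^rp^\Delta)^{1/\Delta}} .
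\]
The claim follows if $C$ is large.

By~\eqref{eq:VV0} and~\eqref{eq:sigmaPi}, $V(q)=V_0(q)+o(\mu)=(1+o(1))a$. We apply Theorem~\ref{thm:main} to the deviation $V(q)$. Taking $\delta'=(1\pm\eps)\delta$ gives the first assertion.

Now suppose that (b) holds and $np^\Delta\to0$. Planting a clique on $(1+o(1))(\delta')^{1/m}np^{\Delta/r}$ vertices gives $\Phi(a)\le(1+o(1))(\delta')^{r/m}n^rp^\Delta\ell/r!$. For the reverse bound let $u\ge0$ be optimal. Write $u=u'+u''$, where $u'$ consists of the coordinates that are at most $\sqrt p$. By~\eqref{eq:kl}, $\|u'\|_\Delta=o(p)$. For $t>\sqrt p$ we have $\kl(p+t,p)\ge t\ell/4$, and for $t>1/4$ we have $\kl(p+t,p)\ge(1-o(1))t\ell$. Hence
\[
\E u''=O(p^\Delta)\qquad\text{and}\qquad\|u''\|_\Delta^\Delta\le(1+o(1))\,\frac{r!\,I(u)}{n^r\ell}.
\]
Expand $f(p+u'+u'')$. The terms involving $u'$ are negligible by Finner's inequality, so
\[
\delta'\le o(1)+\sum_{\emptyset\ne J\subseteq E(F)}p^{-|J|}\,\E\prod_{e\in J}u''_e .
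\]

We show that the terms with $J\ne E(F)$ are $o(1)$. As $u''\le1$, we have $\|u''\|_{1/\omega}=O(p^{\Delta\omega})$ for $\omega\le1$. So Finner's inequality deals with every $J$ that has a fractional matching of weight greater than $|J|/\Delta$.

For any other $J$, the constant weight $1/\Delta$ is a maximum fractional matching. By complementary slackness there are non-negative vertex weights, supported on vertices of degree $\Delta$ in $J$, which sum to $1$ on each edge of $J$. Take a vertex of positive weight. All edges of $F$ through it lie in $J$, so the other $m-1$ vertices have equal weights. If these weights are positive then $J=E(F)$. If they are zero then $J$ is the full star at that vertex.

For the star, let $\beta(i)$ be the mean of $u''$ with its first coordinate fixed to $i$. Then $\beta\le n\,\E u''=o(1)$. Finner's inequality in the link gives
\[
\E\prod_{e\in J}u''_e\le\E\beta^{(m-1)/(r-1)}=o(\E\beta)=o(p^\Delta)=o(p^{|J|}).
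\]

Only $J=E(F)$ remains, and its term is at most $(\|u''\|_\Delta^\Delta/p^\Delta)^{m/r}$. Hence $I(u)\ge(1-o(1))(\delta')^{r/m}n^rp^\Delta\ell/r!$. Since $\eps$ is arbitrary, the second assertion follows from the first.
\end{proof}

\end{document}
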